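\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title[The circle problem for Hilbert modular groups]{The circle problem for Hilbert modular groups\\ of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the true order of the error term when the elements of a Hilbert modular group of degree at least $15$ are counted by their Euclidean norm. From degree $13$ on, we also obtain an asymptotic formula and a local-global principle for each individual sphere.
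\end{abstract}

\maketitle

\section{Introduction}

Let $r_k(n)$ be the number of representations of $n$ as a sum of $k$ squares. The size of the error term in the average of $r_k$ is unknown for $k=2$ and $k=3$, but the question has a complete answer in higher dimensions. It is classical that
\begin{equation}\label{euclid}
 \sum_{n\le X}r_k(n)=c_kX^{k/2}+O\big(X^{k/2-1}\big)
 \qquad\text{for }k\ge 5,
\end{equation}
and this is sharp because the left-hand side is constant between consecutive integers.

The hyperbolic circle problem replaces $\Z^k$ by a discrete group of matrices. If $\|\gamma\|^2$ is the sum of the squares of the entries, a theorem of Selberg gives
\begin{equation}\label{selberg}
 \#\big\{\gamma\in\SL_2(\Z)\,:\,\|\gamma\|^2\le X\big\}=6X+O\big(X^{2/3}\big),
\end{equation}
see \cite[Ch.\,12]{Iw}, while any exponent larger than $1/2$ is expected to be valid. The proof bounds a spectral expansion term by term, and it is difficult to do better. For instance, the main result of \cite{CCLR} gains a power of the logarithm for some pairs of Heegner points. Similar problems are studied in \cite{LP} and \cite{PR} for real hyperbolic spaces, and in \cite{DRS}, \cite{BL} and \cite{CDK} for $\SL_n(\Z)$.

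Now replace $\Z$ by the ring of integers $\Oo$ of a totally real field $F$ of degree $d$. A matrix $\gamma\in\SL_2(\Oo)$ has real conjugates $\gamma_1,\dots,\gamma_d$, and the square of its Euclidean norm is the integer
\[
 Q(\gamma)=\|\gamma_1\|^2+\dots+\|\gamma_d\|^2.
\]
Bruggeman, Grunewald and Miatello \cite{BGM} count matrices with a separate bound for each $\|\gamma_j\|$, and Chamizo and Miatello \cite{CM} apply this to sums of two squares in real quadratic fields. The ball $Q(\gamma)\le X$ contains $\asymp X^d$ matrices. Here the results known to us are the general ones of Gorodnik and Nevo \cite{GN}, which save less than $X^{1/2}$ over the main term. Even the natural analogue of \eqref{selberg}, namely the volume raised to the power $2d/(2d+1)$, would save less than $X^{1/2}$.

Our aim is to show that in large degree this problem has an answer as complete as \eqref{euclid}. Throughout, $\Gamma$ is a congruence subgroup of $\SL_2(\Oo)$ containing $-1$, acting on the product $\Hy^d$ of $d$ hyperbolic planes. We put
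\[
 N(X)=\#\{\gamma\in\Gamma:Q(\gamma)\le X\},
 \qquad
 R(n)=\#\{\gamma\in\Gamma:Q(\gamma)=n\},
 \qquad
 \kappa_\Gamma=\frac{2\pi^d}{\operatorname{vol}(\Gamma\backslash\Hy^d)}.
\]

\begin{theorem}\label{th1}
 If $d\ge 15$, then
 \[
  N(X)=\frac{\kappa_\Gamma}{d!}X^d+O\big(X^{d-1}\big),
 \]
 and the error term is not $o(X^{d-1})$.
\end{theorem}

The second result describes the jumps of $N(X)$. We call $n$ \emph{admissible} if $Q(\gamma)\equiv n\pmod q$ has a solution $\gamma\in\Gamma$ for every $q$.

\begin{theorem}\label{th2}
 If $d\ge 13$, then
 \[
  R(n)=\frac{\kappa_\Gamma}{(d-1)!}\,\mathfrak S(n)\,n^{d-1}+O\big(n^{d-1-1/121}\big),
 \]
 where the singular series \eqref{singular} satisfies $\mathfrak S(n)\asymp 1$ for admissible $n$. In particular, every large admissible integer is a value of $Q$ on $\Gamma$.
\end{theorem}

For arbitrary centres $z,w\in\Hy^d$, and with $\rho$ the hyperbolic distance, define
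\[
 N(X;z,w)=\#\Big\{\gamma\in\Gamma\,:\,\sum_{j=1}^d2\cosh\rho(z_j,\gamma_jw_j)\le X\Big\}.
\]
This is $N(X)$ when $z=w=(i,\dots,i)$. In general there is no integrality, and we miss the exponent of Theorem~\ref{th1} by an amount that tends to zero as $d$ grows.

\begin{theorem}\label{th3}
 If $d\ge 22$, then for all $z,w\in\Hy^d$ and $\eps>0$
 \[
  N(X;z,w)=\frac{\kappa_\Gamma}{d!}X^d+O\big(X^{d-1+\frac{18}{d+18}+\eps}\big).
 \]
\end{theorem}

Finally, let $r(\lambda)$ be the number of representations of $\lambda$ as a sum of two squares in $\Oo$.

\begin{corollary}\label{cor}
 If $d\ge 15$, there is a constant $C_F>0$ such that
 \[
  \sum_{\substack{\lambda\in\Oo\\ \Tr\lambda\le x}}r(\lambda)r(\lambda+1)=C_Fx^d+O\big(x^{d-1}\big),
 \]
 and the error term is not $o(x^{d-1})$.
\end{corollary}

{\sc Remark}.
We obtain nothing for $d\le 12$, and we do not claim that the thresholds for $d$ are the right ones. Written over $\Z$, Theorem~\ref{th2} concerns $m=d+1$ quadratic equations in only $4m-4$ variables. This is beyond what square-root cancellation would give in the usual circle method.

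We apply the circle method to the single equation $Q(\gamma)=n$ and let the group take care of the others. The major arcs are treated by spectral theory. On the minor arcs we factor $\gamma$ to get a bilinear form, a scheme that we take from the work of Bourgain and Kontorovich \cite{BK} on thin groups. The bilinear form is estimated as in Vinogradov's method for zeta sums \cite[\S8.5]{IK} and in the method of Bombieri and Iwaniec \cite{BI}. As in \cite{Bo}, the required mean value comes from decoupling. The point is that a large disc in the hyperboloid model is very close to a cone, and the sectors in the decoupling theorem of Bourgain and Demeter \cite{BD} correspond to sets of bounded hyperbolic diameter. This gives a fixed saving at each place of $F$, and these savings multiply.

\section{Notation and preliminary facts}\label{prelim}

We write $e(t)=e^{2\pi it}$. Implied constants may depend on $F$, $\Gamma$, the centres $z,w$ and $\eps$, and the value of $\eps>0$ may change from line to line.

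Let $V$ be the space of real symmetric $2\times2$ matrices, with the form and the norm
\[
 \langle x,y\rangle=x_{11}y_{22}+x_{22}y_{11}-2x_{12}y_{12},
 \qquad |x|^2=\tr(x^2).
\]
The action $g\cdot x=gxg^t$ of $\SL_2(\R)$ preserves the form. The map $gi\mapsto gg^t$ identifies $\Hy$ with the set of positive definite $x\in V$ of determinant $1$. On this set
\[
 \langle x,y\rangle=2\cosh\rho(x,y),
 \qquad
 \langle I,g\cdot I\rangle=\|g\|^2,
 \qquad
 |x|\le\langle I,x\rangle=\tr x,
\]
and the disc $\{y\in\Hy:\langle x,y\rangle\le c\}$ has area $\pi(c-2)$. The midpoint of $x,y\in\Hy$ is
\begin{equation}\label{midpoint}
 m(x,y)=\frac{x+y}{\sqrt{2+\langle x,y\rangle}}.
\end{equation}

We regard $\Hy^d$ as a subset of $V^d\cong\R^{3d}$, where $\langle x,y\rangle=\sum_j\langle x_j,y_j\rangle$ and $|x|^2=\sum_j|x_j|^2$, and we also write $I$ for $(I,\dots,I)$. A point $o=g\cdot I\in\Hy^d$ determines the Euclidean norm $|x|_o=|g^{-1}\cdot x|$. In coordinates that are orthonormal for this norm, $\langle x,y\rangle$ is the scalar product of $x$ and $Jy$ for an orthogonal matrix $J$. In particular $|\langle x,y\rangle|\le|x|_o|y|_o$.

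Since $\Gamma$ is discrete and acts transitively on the orbit $\Gamma z$, a product of $d$ discs of radius $1$ contains $O(1)$ points of this orbit, wherever it is located. Hence, if each $\Omega_j\subset\Hy$ is covered by $\nu_j$ discs of radius $1$,
\begin{equation}\label{covering}
 \#\big(\Gamma z\cap(\Omega_1\times\dots\times\Omega_d)\big)\ll\nu_1\cdots\nu_d.
\end{equation}
For example, when $B\ge2$ the set
\[
 A(z,o,B)=\big\{x\in\Gamma z\,:\,\langle o_j,x_j\rangle\le B\text{ for }1\le j\le d\big\}
\]
has $O(B^d)$ elements, uniformly in $o$. Stabilizers are finite, so $N(X;z,w)\ll X^d$.

Our generating function is
\begin{equation}\label{theta}
 \Theta_\Gamma(s;z,w)=\sum_{\gamma\in\Gamma}e^{-s\langle z,\gamma w\rangle},
 \qquad
 s=s(\tau)=\frac1X-2\pi i\tau,
\end{equation}
where $X$ is large and $\tau\in\R$. It is trivially $O(X^d)$. We abbreviate
\[
 \Theta(s)=\Theta_\Gamma(s;I,I)=\sum_{\gamma\in\Gamma}e^{-Q(\gamma)/X}e\big(\tau Q(\gamma)\big).
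\]

We shall use the following three known results.

\smallskip

\emph{Spectral gap.} Let $\Gamma'$ be a congruence subgroup of $\SL_2(\Oo)$. Write the points of the joint spectrum of the $d$ Laplace operators on $L^2(\Gamma'\backslash\Hy^d)$ as $(\frac14+t_1^2,\dots,\frac14+t_d^2)$. On the orthogonal complement of the constants, each $t_j$ is either real or purely imaginary with $|t_j|\le 7/64$. For cusp forms this is a theorem of Blomer and Brumley \cite{BB}, and for Eisenstein series every $t_j$ is real.

\smallskip

\emph{Decoupling for the cone} \cite[Th.\,1.2]{BD}. Let $0<\sigma\le1$ and divide the cone
\[
 \big\{(\xi_0,\xi_1,\xi_2)\,:\,\xi_0^2=\xi_1^2+\xi_2^2,\ 1\le\xi_0\le2\big\}
\]
into sectors $\theta$ of aperture $\asymp\sigma$. If the Fourier transform of $f_\theta$ is supported in the $O(\sigma^2)$-neighbourhood of $\theta$, then
\begin{equation}\label{decoupling}
 \Big\|\sum_\theta f_\theta\Big\|_{L^6(\R^3)}\ll\sigma^{-\eps}\Big(\sum_\theta\|f_\theta\|_{L^6(\R^3)}^2\Big)^{1/2}.
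\end{equation}

\smallskip

\emph{The double large sieve} \cite[Lemma 2.4]{BI}. Let $(u_k)$ and $(v_l)$ be finite families in $\R^m$ with $|u_k|\le U$ and $|v_l|\le W$, and let $|\alpha_k|,|\beta_l|\le1$. Then
\begin{equation}\label{dls}
 \Big|\sum_{k,l}\alpha_k\beta_l\,e(u_k\cdot v_l)\Big|^2\ll_m(1+UW)^m\,\mathcal N_1\,\mathcal N_2,
\end{equation}
where $\mathcal N_1$ counts the pairs $(k,k')$ with $|u_k-u_{k'}|\le 1/W$ and $\mathcal N_2$ counts the pairs $(l,l')$ with $|v_l-v_{l'}|\le 1/U$.

\section{An additive lemma}

An orbit in $\Hy^d$ is a sparse subset of $V^d$, but the sums of three of its points are well spread. For $A=A(z,o,B)$, let $E(A,\delta)$ be the number of sextuples of points of $A$ such that
\[
 \big|x^{(1)}+x^{(2)}+x^{(3)}-x^{(4)}-x^{(5)}-x^{(6)}\big|_o\le\delta.
\]

\begin{lemma}\label{energy}
 For $B^{-1}\le\delta\le B$ we have, uniformly in $o$,
 \[
  E(A,\delta)\ll B^\eps\big(B^3(1+\delta B)(1+\delta)\big)^d.
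 \]
 In particular $E(A,0)\ll B^{3d+\eps}$.
\end{lemma}

\begin{proof}
 We only use \eqref{covering}, which is preserved when the orbit is moved by an element of $\SL_2(\R)^d$. So we may assume $o=I$.

 Choose $\varphi$ on $\R^{3d}$ whose Fourier transform is smooth, even, nonnegative, compactly supported and at least $1$ on the unit ball. For $A'\subset A$ put
 \[
  f_{A'}(\omega)=\varphi(\delta\omega)\sum_{x\in A'}e(x\cdot\omega).
 \]
 The Fourier transform of $\varphi^6$ is nonnegative and is $\gg1$ on the unit ball. Therefore
 \[
  E(A,\delta)\ll\delta^{3d}\|f_A\|_6^6.
 \]

 In each factor $V$ we use the coordinates $\xi_0=(x_{11}+x_{22})/2$, $\xi_1=(x_{11}-x_{22})/2$ and $\xi_2=x_{12}$. Then $\Hy$ is the surface $\xi_0=\sqrt{1+\varrho^2}$, with $\varrho^2=\xi_1^2+\xi_2^2$. The disc $\varrho\le M$ is covered by $O(1+M)$ unit discs. For $M\ge1$, a sector of aperture $\sigma$ in the annulus $\varrho\asymp M$ is covered by $O(1+M\sigma)$ unit discs. It follows that the intersection of $\Hy$ with a Euclidean ball of radius $O(\delta)$ is covered by $O(1+\delta)$ unit discs. Indeed, it lies either in a disc $\varrho\ll1+\delta$, or in a sector of aperture $O(\delta/M)$ of an annulus $\varrho\asymp M$.

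 By \eqref{covering}, each point of $A$ has $O((1+\delta)^d)$ points of $A$ at distance $O(\delta)$. Plancherel's theorem then gives
 \begin{equation}\label{piece}
  \delta^{3d}\|f_{A'}\|_6^6\le\|f_{A'}\|_\infty^4\,\delta^{3d}\|f_{A'}\|_2^2\ll(\#A')^5(1+\delta)^d.
 \end{equation}

 Divide each factor into the central disc $\varrho<1+\delta$ and dyadic annuli $M\le\varrho<2M$ with $1+\delta\le M\ll B$. At the cost of a power of $\log B$, we can restrict $A$ to one of these regions in each factor.

 Suppose that the $j$-th region is an annulus with parameter $M$, and put
 \[
  \sigma_j=M^{-1}\sqrt{1+\delta M}\le 1.
 \]
 The annulus is at distance $O(1/M)$ from the cone $\xi_0=\varrho$. After division by $M$, its $O(\delta)$-neighbourhood therefore lies within $O(\sigma_j^2)$ of the truncated cone. We cut the annulus into $k_j\ll1/\sigma_j$ sectors, each covered by $\nu_j\ll M\sigma_j$ unit discs. Note that
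 \[
  k_j^3\nu_j^5\ll M^5\sigma_j^2\ll B^3(1+\delta B).
 \]
 If the $j$-th region is the central disc, we do not cut it. Then $k_j=1$ and $\nu_j\ll1+\delta$, and the same bound for $k_j^3\nu_j^5$ holds because $\delta\le B$.

 Apply \eqref{decoupling} in the variable $\omega_j$ with the other variables fixed, and then integrate in those variables using Minkowski's inequality. Doing this successively for each annulus, we get
 \[
  \|f_A\|_6\ll B^\eps\Big(\sum_{A'}\|f_{A'}\|_6^2\Big)^{1/2},
 \]
 where $A'$ runs over the intersections of $A$ with the $\prod k_j$ products of pieces. Each of them has $\#A'\ll\prod\nu_j$, and \eqref{piece} gives
 \[
  \delta^{3d}\|f_A\|_6^6\ll B^\eps(1+\delta)^d\prod_{j=1}^dk_j^3\nu_j^5.
 \]
 This is the first assertion. The second follows on taking $\delta=1/B$.
\end{proof}

\section{A spectral bound uniform in the level}

For small $\tau$ we estimate \eqref{theta} by splitting the spectrum into dyadic boxes, as in \cite[Th.\,4.2]{BGM} and \cite[Lemma 4.1]{CM}. We include the argument because we need constants that do not depend on the subgroup.

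\begin{lemma}\label{spectral}
 Let $\Gamma'\subset\Gamma$ be a congruence subgroup containing $-1$. If $|s|\le1$ and $L=X|s|$, then
 \[
  \Theta_{\Gamma'}(s;z,w)=\kappa_{\Gamma'}\frac{e^{-2ds}}{s^d}+O\big((X^{1/2}L)^d+X^{5d/8}\big).
 \]
 The implied constant is independent of $\Gamma'$, and depends on $z$ and $w$ only through their $\Gamma$-orbits.
\end{lemma}

\begin{proof}
 The Selberg transform of the kernel $e^{-s\langle x,y\rangle}$ on $\Hy$ is
 \[
  h(t)=\int_0^\infty\!\!\int_{\R}e^{-s(\xi^2+\eta^2+1)/\eta}\,\eta^{1/2+it}\,\frac{d\xi\,d\eta}{\eta^2}
  =2\sqrt{\pi/s}\,K_{it}(2s),
 \]
 and $h(i/2)=\pi e^{-2s}/s$. Thus $\frac12\Theta_{\Gamma'}$ is the kernel of the operator on $L^2(\Gamma'\backslash\Hy^d)$ with spectral multiplier $h(t_1)\cdots h(t_d)$. The constant functions give the stated main term.

 To bound $h$, recall that
 \[
  K_\nu(2s)=\frac{\pi\big(I_{-\nu}(2s)-I_\nu(2s)\big)}{2\sin\pi\nu},
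  \qquad
  I_\nu(2s)=\sum_{k\ge0}\frac{s^{2k+\nu}}{k!\,\Gamma(k+1+\nu)}.
 \]
 We have $\pi/2-|\arg s|=\arcsin(1/L)\ge1/L$. So Stirling's formula gives
 \[
  h(t)\ll|s|^{-1/2}|t|^{-1/2}e^{-|t|/L}
  \qquad\text{for real $t$ with $|t|\ge2$}.
 \]
 The same series give $h(t)\ll|s|^{-5/8}\le X^{5/8}$ on the boundary of the rectangle $|\Re t|\le2$, $|\Im t|\le1/8$, and hence inside it by the maximum principle.

 Let $T=(T_1,\dots,T_d)$ with $T_j\in\{1,2,4,\dots\}$. On the orthogonal complement of the constants, let $P_T$ be the spectral projection given by the conditions $T_j\le|t_j|<2T_j$, where the lower bound is omitted if $T_j=1$. Let $M_T$ be the operator that averages over the product of the discs of radii $c/T_j$. If $c>0$ is a small absolute constant, its multiplier is at least $2^{-d}$ on the range of $P_T$, because $|\eta^{1/2+it_j}-1|\le1/2$ on the disc of radius $c/T_j$ about $i$. By unfolding, its kernel satisfies
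 \[
  \|M_T(z,\cdot)\|_2^2\ll(T_1\cdots T_d)^2\,\#\{\gamma\in\Gamma':\rho(z_j,\gamma_jz_j)\le2c\text{ for all }j\}.
 \]
 The last factor can only increase if we replace $\Gamma'$ by $\Gamma$, and then it depends only on $\Gamma z$.

 The part of our operator corresponding to $P_T$ can be written as $M_TD_TM_T$, where the norm of $D_T$ is $O(\sup\prod_j|h(t_j)|)$, the supremum being taken over the spectrum in the box. Its kernel at $(z,w)$ is therefore $O(\prod_jT_j^2\sup|h(t_j)|)$. The sum over $T$ converges locally uniformly in $(z,w)$. Since $7/64<1/8$, it is
 \[
  \ll\Big(X^{5/8}+|s|^{-1/2}\sum_{k\ge1}2^{3k/2}e^{-2^k/L}\Big)^d\ll\big(X^{5/8}+X^{1/2}L\big)^d.
  \qedhere
 \]
\end{proof}

\section{Bilinear estimates}

Lemma~\ref{spectral} says nothing once $|\tau|\ge X^{-1/2}$. The purpose of this section is to obtain a substitute. By Dirichlet's theorem, every real $\tau$ can be written as
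\begin{equation}\label{dirichlet}
 \tau=\frac aq+\beta,
 \qquad (a,q)=1,\qquad 1\le q\le\sqrt X,\qquad|\beta|\le\frac1{q\sqrt X}.
\end{equation}
For such a representation we put $Z=q(1+X|\beta|)$.

\begin{proposition}\label{weyl}
 Under \eqref{dirichlet} we have
 \begin{equation}\label{weyl1}
  \Theta(s)\ll X^{d+\eps}Z^{-d/6}.
 \end{equation}
 For arbitrary $z,w\in\Hy^d$ and $X^{-1}\le|\tau|\le1$ we have
 \begin{equation}\label{weyl2}
  \Theta_\Gamma(s;z,w)\ll X^{d+\eps}\Big(|\tau|+\frac1{X|\tau|}\Big)^{d/18}.
 \end{equation}
\end{proposition}

The proof needs three lemmas. The first one factors $\gamma$ by cutting the segment from $z$ to $\gamma w$ at its midpoint. Put $B=6X^{(1+\eps)/2}$, $A=A(z,o,B)$ and $A'=A(w,o,B)$, and define
\[
 S(o)=\sup_{|a_x|,|b_y|\le1}\Big|\sum_{x\in A}\sum_{y\in A'}a_xb_y\,e\big(\tau\langle x,y\rangle\big)\Big|.
\]

\begin{lemma}\label{factor}
 If $\mathcal F$ is a fundamental domain for $\Gamma$ in $\Hy^d$, then
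 \[
  \Theta_\Gamma(s;z,w)\ll1+(\log X)^d\int_{\mathcal F}S(o)\,do.
 \]
\end{lemma}

\begin{proof}
 Take a smooth $\chi\ge0$ supported in $[1/2,2]$ such that $\sum_Y\chi(c/Y)=1$ for $c\ge1$, where $Y$ runs over $1,2,4,\dots$. Insert this partition of unity into \eqref{theta} in each factor, with $c=2+\langle z_j,\gamma_jw_j\rangle$ and $Y=Y_j$. By the exponential decay, the terms with some $Y_j>X^{1+\eps}$ contribute $O(1)$. There remain $O((\log X)^d)$ choices of $(Y_1,\dots,Y_d)$, and we fix one.

 Take a smooth $\phi\ge0$ supported in $[1,4]$ with $\pi\int_2^\infty\phi=1$. Then for each $\gamma$
 \[
  1=\int_{\Hy^d}\prod_j\phi\big(\langle p_j,m(z_j,\gamma_jw_j)\rangle\big)\,dp.
 \]
 Insert this identity and write $p=\gamma'o$ with $o\in\mathcal F$ and $\gamma'\in\Gamma$. The points $x=\gamma'^{-1}z$ and $y=\gamma'^{-1}\gamma w$ run independently over the two orbits. Up to a constant factor coming from the stabilizers, our part of the sum becomes
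 \[
  \int_{\mathcal F}\sum_{x\in\Gamma z}\sum_{y\in\Gamma w}e\big(\tau\langle x,y\rangle\big)\prod_jW_j\;do,
 \]
 where, by \eqref{midpoint} and with $c_j=2+\langle x_j,y_j\rangle$,
 \[
  W_j=\chi\Big(\frac{c_j}{Y_j}\Big)\,\phi\Big(\frac{\langle o_j,x_j+y_j\rangle}{\sqrt{c_j}}\Big)\,e^{-(c_j-2)/X}.
 \]
 This weight vanishes unless $\langle o_j,x_j\rangle$ and $\langle o_j,y_j\rangle$ are both at most $6\sqrt{Y_j}\le B$. We restrict $x$ and $y$ accordingly.

 Write $o=g\cdot I$, $x_j=\sqrt{Y_j}\,g_j\cdot u$ and $y_j=\sqrt{Y_j}\,g_j\cdot v$, so that $|u|,|v|\le6$. With $b=2/Y_j+\langle u,v\rangle$ we have
 \[
  W_j=\chi(b)\,\phi\big(b^{-1/2}\tr(u+v)\big)\,e^{2/X}e^{-bY_j/X}.
 \]
 This formula defines a smooth function of $(u,v)\in V^2$. On bounded sets its derivatives are bounded independently of $X$, $Y_j$ and $o$. After multiplying by a fixed cutoff, Fourier inversion expresses it as an integral, of total mass $O(1)$, of products of an exponential in $u$ and an exponential in $v$. Hence the double sum is $O(S(o))$.
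\end{proof}

When $z=w=I$, both orbits lie in the lattice $\Lambda\subset V^d$ of symmetric matrices with entries in $\Oo$, on which $\langle\cdot,\cdot\rangle$ takes integer values. This lattice looks distorted from a point $o$ high in a cusp. To measure the distortion, let $\ell_1,\dots,\ell_{3d}$ be its successive minima for the norm $|\cdot|_o$, and put
\[
 D(o)=\prod_{k=1}^{3d}\max(\ell_k,\ell_k^{-1}).
\]

\begin{lemma}\label{cusp}
 The function $D(o)^{1/18}$ is integrable on $\mathcal F$.
\end{lemma}

\begin{proof}
 The function is $\Gamma$-invariant. By reduction theory \cite[Ch.\,I]{vdG}, it is enough to consider the points $o=g_0(\xi_j+i\eta_j)_j$, where $g_0$ belongs to a finite subset of $\SL_2(F)$, $\xi_j\ll1$ and $\eta_1\asymp\dots\asymp\eta_d\asymp\eta\gg1$. The part with $\eta$ in a dyadic interval has volume $O(\eta^{-d})$.

 The lattice $g_0^{-1}\cdot\Lambda$ is commensurable with $\Lambda$, and
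 \[
  |g_0\cdot x|_o\asymp\eta^{-1}|x_{11}|+|x_{12}|+\eta|x_{22}|,
 \]
 where each entry is regarded as a vector in $\R^d$. So the successive minima have sizes $\eta^{-1}$, $1$ and $\eta$, each occurring $d$ times. Thus $D(o)^{1/18}\asymp\eta^{d/9}$, and the dyadic sum converges.
\end{proof}

The third lemma is a standard consequence of the large sieve.

\begin{lemma}\label{matrix}
 Assume \eqref{dirichlet}. If $u$ and $v$ run over the integers in intervals of lengths $U$ and $W$, the square of the operator norm of the matrix $\big(e(\tau uv)\big)$ is
 \[
  \ll\Big(1+\frac U{\sqrt X}\Big)\Big(1+\frac W{\sqrt X}\Big)\frac XZ.
 \]
\end{lemma}

\begin{proof}
 Splitting the matrix into blocks, we may assume $U=W=\sqrt X$. By the large sieve inequality \cite[Ch.\,7]{IK}, the square of the norm is
 \[
  \ll\sqrt X\;\#\big\{|k|\le\sqrt X\,:\,\operatorname{dist}(\tau k,\Z)\le X^{-1/2}\big\}.
 \]
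 Such $k$ satisfy $\operatorname{dist}(ak/q,\Z)\le2/q$, so they lie in at most five classes modulo $q$. Along a class, $\tau k$ moves modulo $1$ in steps $q\beta$, and it travels a total distance at most $2$. The number of $k$ is therefore
 \[
  \ll\min\Big(\frac{\sqrt X}q,\frac1{q|\beta|\sqrt X}\Big)\ll\frac{\sqrt X}Z,
 \]
 where we have used that both terms in the minimum are at least $1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{weyl}]
 Let $S$ be one of the sums in the definition of $S(o)$. By H\"older's inequality, there are numbers $c_x$ of modulus $1$ such that
 \begin{align*}
  |S|^3&\le(\#A)^2\sum_{x\in A}c_x\Big(\sum_{y\in A'}b_y\,e\big(\tau\langle x,y\rangle\big)\Big)^3\\
  &\le(\#A)^2\sum_{\mathbf y\in A'^3}\Big|\sum_{x\in A}c_x\,e\big(\tau\langle x,v_{\mathbf y}\rangle\big)\Big|,
 \end{align*}
 where $v_{\mathbf y}$ is the sum of the three points in $\mathbf y$. We cube this and apply H\"older's inequality to the sum over $\mathbf y$. Since $\#A,\#A'\ll B^d$, we get
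 \begin{equation}\label{holder}
  |S|^9\ll B^{12d}\,|S^*|
  \qquad\text{with}\quad
  S^*=\sum_{\mathbf x\in A^3}\sum_{\mathbf y\in A'^3}\alpha_{\mathbf x}\beta_{\mathbf y}\,e\big(\tau\langle u_{\mathbf x},v_{\mathbf y}\rangle\big).
 \end{equation}
 Here $|\alpha_{\mathbf x}|=|\beta_{\mathbf y}|=1$ and $u_{\mathbf x}$ is the sum of the three points in $\mathbf x$. Note that $|u_{\mathbf x}|_o,|v_{\mathbf y}|_o\le 3dB$.

 Suppose first that $z=w=I$. Take a reduced basis $e_1,\dots,e_{3d}$ of $\Lambda$ for $|\cdot|_o$, so that $|\sum u_ke_k|_o\asymp\max|u_k|\ell_k$ with constants depending only on $d$. For $u,v\in\Lambda$, write $u=\sum u_ke_k$ and $v_k=\langle e_k,v\rangle$. The integers $v_k$ determine $v$, and $\langle u,v\rangle=\sum u_kv_k$. For the vectors occurring in $S^*$ we have
 \[
  u_k\ll B/\ell_k,\qquad v_k\ll B\ell_k.
 \]
 Thus $\big(e(\tau\langle u,v\rangle)\big)$ is a submatrix of a tensor product of $3d$ matrices as in Lemma~\ref{matrix}. Grouping equal values of $u_{\mathbf x}$ and of $v_{\mathbf y}$, and using Lemma~\ref{energy},
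 \[
  |S^*|^2\ll X^\eps D(o)\Big(\frac XZ\Big)^{3d}E(A,0)E(A',0)\ll X^{6d+\eps}Z^{-3d}D(o).
 \]
 By \eqref{holder}, $S(o)^{18}\ll X^{18d+\eps}Z^{-3d}D(o)$. Now \eqref{weyl1} follows from Lemmas~\ref{factor} and~\ref{cusp}.

 For general centres we apply \eqref{dls} to the vectors $u_{\mathbf x}$ and $\tau Jv_{\mathbf y}$, with $J$ as in \S\ref{prelim}. Put $\delta=1/(|\tau|B)$, which lies in $[B^{-1},B]$. By Lemma~\ref{energy},
 \begin{align*}
  |S^*|^2&\ll\big(|\tau|B^2\big)^{3d}E(A,\delta)E(A',\delta)\\
  &\ll X^\eps\Big((|\tau|X)^3\,X^3\,|\tau|^{-2}\Big(1+\frac1{\tau^2X}\Big)\Big)^d
  =X^{6d+\eps}\Big(|\tau|+\frac1{X|\tau|}\Big)^d.
 \end{align*}
 This is uniform in $o$, and $\mathcal F$ has finite volume. So \eqref{weyl2} follows from \eqref{holder} and Lemma~\ref{factor}.
\end{proof}

\section{Local densities}

In this section $d\ge13$. Put $P=X^{1/20}$. The \emph{major arcs} are the disjoint intervals
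\[
 \tau=\frac aq+\beta,\qquad(a,q)=1,\qquad q\le P,\qquad|\beta|\le\frac P{qX},
\]
and the rest of $\R/\Z$ forms the \emph{minor arcs}.

Let $\Gamma_q$ be the subgroup of matrices in $\Gamma$ that are congruent to $\pm1$ modulo $q\Oo$. Its index is at most $q^{3d}$, and $Q$ is constant modulo $q$ on each coset. Define
\[
 G(q,a)=\frac1{[\Gamma:\Gamma_q]}\sum_{\gamma\in\Gamma/\Gamma_q}e\Big(\frac{aQ(\gamma)}q\Big).
\]

\begin{lemma}\label{major}
 On the major arcs we have
 \[
  \Theta\big(s(\tau)\big)=\kappa_\Gamma\,G(q,a)\,\frac{e^{-2ds(\beta)}}{s(\beta)^d}+O\big(X^{31d/40}\big).
 \]
 Moreover $G(q,a)\ll q^{-d/6+\eps}$ for all coprime $a$ and $q$.
\end{lemma}

\begin{proof}
 Splitting the sum into cosets,
 \[
  \Theta\big(s(\tau)\big)=\sum_{\gamma\in\Gamma/\Gamma_q}e\Big(\frac{aQ(\gamma)}q\Big)\,\Theta_{\Gamma_q}\big(s(\beta);\gamma^{-1}\cdot I,I\big).
 \]
 We apply Lemma~\ref{spectral} with $L\ll P$ and $\kappa_{\Gamma_q}=\kappa_\Gamma/[\Gamma:\Gamma_q]$. The total error is $O(P^{3d}X^{5d/8})$, which proves the formula. For the second assertion, take $\beta=0$ and $X=q^{20}$ and compare the formula with \eqref{weyl1}.
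\end{proof}

Since $d/6>2$, the singular series
\begin{equation}\label{singular}
 \mathfrak S(n)=\sum_{q=1}^\infty\ \sum_{\substack{a\bmod q\\(a,q)=1}}G(q,a)\,e\Big(-\frac{an}q\Big)
\end{equation}
converges absolutely, and $\mathfrak S(n)\ll1$.

\begin{proposition}\label{positive}
 We have $\mathfrak S(n)\gg1$ for admissible $n$.
\end{proposition}

\begin{proof}
 Let $\overline\Gamma$ be the closure of $\Gamma$ in $\SL_2(\Oo\otimes\widehat\Z)$, and let $\mu$ be the image under $Q$ of its Haar probability measure. Then \eqref{singular} is the Fourier series of $\mu$. So $\mathfrak S$ extends continuously to $\widehat\Z$ and is the density of $\mu$. The admissible integers lie in the compact set $Q(\overline\Gamma)$, and it is enough to prove that $\mathfrak S(n)>0$ for each $n=Q(\gamma)$ with $\gamma\in\overline\Gamma$.

 By strong approximation, $\overline\Gamma$ contains an open subgroup $\prod_pU_p$ with $U_p=\SL_2(\Oo\otimes\Z_p)$ for large $p$. Hence $\mu$ dominates a positive multiple of $\prod_p\mu_p$, where $\mu_p$ is the image of the uniform measure on $\gamma U_p$. For large $p$ the Fourier coefficients of $\mu_p$ are the numbers $G(p^k,a)$, so its density is $1+O(p^{-7/6+\eps})$. The product of these densities over all sufficiently large $p$ is at least $1/2$.

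 For each of the other primes, it suffices to find a point of $\gamma U_p$ where $Q=n$ and the differential of $Q$ on $\SL_2(F\otimes\Q_p)$ is nonzero. Indeed, $\mu_p$ then dominates a positive multiple of Haar measure near $n$. If $\gamma$ is not a critical point there is nothing to prove, so assume that it is.

 Over $\overline\Q_p$, the function $Q$ is the sum of the functions $\|\gamma_j\|^2$ on $d$ copies of $\SL_2$. On each copy use the coordinates
 \begin{equation}\label{coords}
  \begin{pmatrix}y_1+y_3&y_2+y_4\\y_4-y_2&y_1-y_3\end{pmatrix},
  \qquad y_1^2+y_2^2=y_3^2+y_4^2+1,
 \end{equation}
 in which the sum of the squares of the entries is
 \[
  4(y_3^2+y_4^2)+2=4(y_1^2+y_2^2)-2.
 \]
 At a critical point either $y_3=y_4=0$ or $y_1=y_2=0$, and in both cases the Hessian has rank~$2$. So the Hessian of $Q$ at $\gamma$ has rank $2d\ge5$, and the corresponding quadratic form $\mathcal H$ has a nonsingular zero $v_0$ over $\Q_p$. In analytic coordinates centred at $\gamma$, the function $t^{-2}(Q(tv)-n)$ is analytic near $(t,v)=(0,v_0)$ and equals $\mathcal H(v)$ at $t=0$. By the implicit function theorem, for small $t\ne0$ it has a nonsingular zero $v$ close to $v_0$. Then $tv$ is the required point.
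\end{proof}

\section{Proof of the main results}

We shall use the inversion formula
\begin{equation}\label{laplace}
 \int_\R s^{-k}e^{su}\,d\tau=\frac{u^{k-1}}{(k-1)!}
 \qquad(u>0,\ k\ge2).
\end{equation}
For each $\tau$ we fix a representation \eqref{dirichlet}. On the minor arcs we have $Z>P$. Also, $Z\le Z_0$ forces $q\le Z_0$ and $|\beta|\le Z_0/(qX)$, so the set of $\tau\in\R/\Z$ with $Z\le Z_0$ has measure $O(Z_0^2/X)$.

\begin{proof}[Proof of Theorem~\ref{th2}]
 Take $X=n$. By orthogonality,
 \[
  R(n)=\int_{\R/\Z}\Theta(s)e^{sn}\,d\tau.
 \]
 By \eqref{weyl1} and a dyadic decomposition in $Z$, the minor arcs contribute
 \begin{equation}\label{minor}
  \ll X^{d-1+\eps}P^{2-d/6}\ll X^{d-1-1/120+\eps}.
 \end{equation}

 On the major arcs, the error term in Lemma~\ref{major} contributes $O(X^{d-2})$. In the main term we extend the integral over $\beta$ to $\R$. The cost is
 \[
  \ll X^{d-1}\sum_{q\le P}q^{1-d/6+\eps}(q/P)^{d-1},
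 \]
 which is within the bound \eqref{minor}. So is the cost of then extending the sum to all $q$. By \eqref{laplace}, what remains is $\kappa_\Gamma\mathfrak S(n)(n-2d)^{d-1}/(d-1)!$. This proves the asymptotic formula, and Proposition~\ref{positive} gives the rest.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
 On an interval $[n,n+1)$ the function $N(X)$ is constant, while the main term varies by $\asymp n^{d-1}$. This proves the last assertion, and it allows us to assume that $X$ is an integer. Then
 \[
  N(X)=\int_{-1/2}^{1/2}\Theta(s)\frac{e^{sX}}{1-e^{-s}}\,d\tau,
 \]
 and $(1-e^{-s})^{-1}=s^{-1}+O(1)$ in the range of integration. Put $\tau_0=X^{-1/2-1/d}$. We distinguish three ranges.

 In the range $|\tau|\le\tau_0$ we use Lemma~\ref{spectral}. Its error term contributes
 \begin{equation}\label{low}
  \ll\int_{-\tau_0}^{\tau_0}\big((X^{3/2}|s|)^d+X^{5d/8}\big)\frac{d\tau}{|s|}
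  \ll(X^{3/2}\tau_0)^d+X^{5d/8}\log X\ll X^{d-1}.
 \end{equation}
 By \eqref{laplace}, its main term contributes
 \[
  \frac{\kappa_\Gamma}{d!}(X-2d)^d+O\big(X^{d-1}+\tau_0^{-d}\big)=\frac{\kappa_\Gamma}{d!}X^d+O\big(X^{d-1}\big).
 \]

 In the range $\tau_0<|\tau|\le X^{-1/2}$ we use \eqref{weyl1} with $a=0$ and $q=1$. The contribution is
 \[
  \ll X^{d+\eps}(X\tau_0)^{-d/6}=X^{d-(d-2)/12+\eps},
 \]
 which is $O(X^{d-1})$ because $d\ge15$.

 In the range $X^{-1/2}<|\tau|\le1/2$ we have $1\le|a|\le q$ and $|\tau|\asymp|a|/q$. For $Z_0\le X$, the integral of $1/|\tau|$ over the part where $Z\le Z_0$ is
 \[
  \ll\sum_{q\le Z_0}\ \sum_{1\le|a|\le q}\frac q{|a|}\cdot\frac{Z_0}{qX}\ll\frac{Z_0^2\log X}X.
 \]
 Hence the minor arcs again satisfy the bound \eqref{minor}. By Lemma~\ref{major}, the major arcs in this range contribute
 \[
  \ll X^{d-1}\sum_{q\le P}\ \sum_{1\le|a|\le q}\frac q{|a|}\,q^{-d/6+\eps}+X^{31d/40}\log X\ll X^{d-1}.
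  \qedhere
 \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th3}]
 Put $H=X^{18/(d+18)}$. Take a smooth $\psi\ge0$ of integral $1$ supported in $[-1,1]$, and let $\Psi(\zeta)=\int e^{\zeta u}\psi(u)\,du$. By Laplace inversion,
 \[
  \int_\R N(X+Hu;z,w)\,\psi(u)\,du=\int_\R\Theta_\Gamma(s;z,w)\,e^{sX}\,\Psi(Hs)\,\frac{d\tau}s.
 \]
 The left-hand side lies between $N(X-H;z,w)$ and $N(X+H;z,w)$. So it is enough to show that the right-hand side is $\kappa_\Gamma X^d/d!+O(HX^{d-1+\eps})$.

 We have $\Psi(Hs)\ll_k(1+H|\tau|)^{-k}$ for every $k\ge0$. The range $|\tau|>X^\eps/H$ is therefore negligible by the trivial bound. By Lemma~\ref{spectral}, \eqref{laplace} and \eqref{low}, the range $|\tau|\le\tau_0$ gives
 \[
  \frac{\kappa_\Gamma}{d!}\int_\R(X+Hu-2d)^d\,\psi(u)\,du+O\big(X^{d-1}\big)=\frac{\kappa_\Gamma}{d!}X^d+O\big(HX^{d-1}\big).
 \]
 Finally, $d\ge22$ implies $\frac12-\frac1d\ge\frac{18}{d+18}$, that is, $X\tau_0\ge H$. By \eqref{weyl2}, the intermediate range contributes
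 \[
  \ll X^{d+\eps}H^{-d/18}=HX^{d-1+\eps}.
  \qedhere
 \]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
 We use the substitution of \cite[Cor.\,12.2]{Iw}, adapted to rings of integers in \cite[Lemma 3.2]{CM}. Let $\Gamma$ consist of the matrices in $\SL_2(\Oo)$ with $\gamma_{11}\equiv\gamma_{22}$ and $\gamma_{12}\equiv\gamma_{21}$ modulo $2\Oo$. This is a congruence subgroup containing $-1$, and \eqref{coords} is a bijection between $\Gamma$ and the solutions of $y_1^2+y_2^2=y_3^2+y_4^2+1$ in $\Oo^4$. If $\lambda=y_3^2+y_4^2$, then $Q(\gamma)=4\Tr\lambda+2d$. So the sum in the statement equals $N(4x+2d)$, and Theorem~\ref{th1} gives the result with $C_F=4^d\kappa_\Gamma/d!$.
\end{proof}

\end{document}
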